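\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Le}[Th]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\En}{\mathcal E}
\newcommand{\Tg}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\G}{\mathcal G}
\newcommand{\Op}{O_{\prec}}
\newcommand{\Proof}{\noindent{\bf\underline{Proof}: }}
\newcommand{\EProof}{\hfill$\Box$\medskip}
\newcommand{\Step}[1]{\smallskip\noindent{\bf Step #1.}}

\title{Coarsening by thermal noise in the Cahn-Hilliard-Cook equation:\\ sharp interface limit with annihilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\footnotetext{AMS subject classifications. 60H15, 60F17, 35B25, 82C26.\\
{\em Key words and phrases}: Cahn-Hilliard, logarithmic nonlinearity, conservative white noise, sharp interface limit, coarsening.}

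\section*{R\'esum\'e}
On \'etudie l'\'equation de Cahn-Hilliard-Cook logarithmique sur un grand cercle, \`a basse temp\'erature. Les interfaces convergent vers un syst\`eme explicite de diffusions qui s'annihilent deux \`a deux, et leur nombre moyen d\'ecro\^{\i}t comme $t^{-1/3}$.

\section*{Abstract}
We study the Cahn-Hilliard-Cook equation with the double logarithmic nonlinearity and conservative space-time white noise, on a circle of large length $L$ and at low temperature $T$. On the time scale $L^3/T$, the solution converges to an explicit Markov process of step functions. Each domain is translated by an independent Brownian motion, with a variance inversely proportional to its length, and two interfaces annihilate when they meet. The convergence holds globally in time, through all the annihilations. For the limit we prove the $t^{1/3}$ coarsening law, with upper and lower bounds of the same order.

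\section*{Introduction and main results}
The Cahn-Hilliard-Cook equation was introduced to explain how thermal fluctuations act on the separation of an alloy into phases \cite{Co,La}. On the circle $\T_L=\R/L\mathbb Z$ it reads
\begin{equation}\label{CH}
\partial_tu=\partial_x^2\big(-\partial_x^2u+\psi(u)+\eta\big)+\sqrt{2T}\,\partial_x\dot w,\qquad \psi(u)=\ln\frac{1+u}{1-u}-\kappa u .
\end{equation}
Here $\dot w$ is a space-time white noise, $T$ is the temperature, and $\eta$ is a signed reflection measure carried by $\{|u|=1\}$. On an interval, existence and uniqueness were proved in \cite{DZ} for one reflection, by Gouden\`ege \cite{G} for one singular nonlinearity, and in \cite{DG} for the full model. We address the question for which the model was made: how do the phases evolve?

Fix $\kappa>2$ and let $W$ be the primitive of $\psi$ with $\min W=0$. It is even and has two wells $\pm m$, with $0<m<1$. Set
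\[
\En(u)=\int_{\T_L}\Big(\frac12u'^2+W(u)\Big),\qquad \sigma=\int_{-m}^m\sqrt{2W}.
\]
A profile of bounded energy consists of domains where $u\approx\pm m$, separated by kinks of energy about $\sigma$. Without noise, the speed of the kinks is exponentially small in their distance \cite{ABF,BX,SW}. With noise, the prediction in physics is that the domains diffuse, that the kinks annihilate, and that the mean length of a domain grows like $t^{1/3}$; see \cite{KM}, and \cite{CKS} for a lattice model.

For the non-conservative Allen-Cahn equation, the limit of one kink was obtained in \cite{F,BDP}, and that of several annihilating kinks in \cite{We}. For the Cahn-Hilliard equation less is known. Antonopoulou, Bl\"omker and Karali \cite{ABK} derived equations for several kinks, for a small noise which is regular in space, and as long as the kinks stay apart. Bertini, Brassesco and Butt\`a \cite{BBB} treated the white noise for one kink on the line. To our knowledge, neither the limit of several kinks under thermal noise nor their annihilation has been established.

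We first define the limit. Let $U_0:\T_1\to\{-1,1\}$ have $n\ge2$ jumps $\xi_1,\dots,\xi_n$ in cyclic order, and let $\ell_j=\xi_{j+1}-\xi_j$. The jumps move according to
\begin{equation}\label{lim}
d\xi_i=\frac{dB_{i-1}}{\sqrt{\ell_{i-1}}}+\frac{dB_i}{\sqrt{\ell_i}},\qquad i\in\mathbb Z/n\mathbb Z,
\end{equation}
where the $B_j$ are independent Brownian motions. When a length vanishes, its two end points are removed and the system restarts with $n-2$ jumps. We show in Section \ref{S2} that this defines a process $(U_t)_{t\ge0}$ of step functions. Its space average $\bar U$ is constant.

By a solution of \eqref{CH} we mean a continuous adapted process which solves the equation with $\eta=0$ until it first touches $\pm1$. Nothing else about the reflection is needed.

\begin{Th}\label{main}
There is an absolute constant $k_0$ with the following property. Let $L\to\infty$, and let $T=T_L$ satisfy
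\[
T\le L^{-k_0},\qquad \ln(1/T)=o(L).
\]
Let $u_L$ solve \eqref{CH} with deterministic initial data such that $u_L(0,L\,\cdot)\to mU_0$ in $L^2(\T_1)$ and $\En(u_L(0))\to n\sigma$. Then
\[
\frac1m\,u_L\Big(\frac{2m^2L^3}{T}\,t,\;Lx\Big)\longrightarrow U_t(x)\quad\text{in law in } \mathcal C\big([0,\infty);L^2(\T_1)\big).
\]
On every bounded interval of the rescaled time, the probability that $u_L$ touches $\pm1$ tends to $0$.
\end{Th}

\begin{Th}\label{rate}
Let $N_t$ be the number of jumps of $U_t$. There are absolute constants $c,C>0$ such that, for every $U_0$,
\[
\E N_t\le 2+Ct^{-1/3}\quad(t>0),\qquad
\E N_t\ge c\,(1-|\bar U|)\,t^{-1/3}\quad\big(\|U_0-\bar U\|_{H^{-1}}^3\le t\le1\big).
\]
\end{Th}

We use the slow manifold of \cite{CP,BX}. Although the noise is small, its second order effect on the kinks lives on the same time scale as their diffusion, as in the finite dimensional theory of \cite{Ka}. The main computation (Lemma \ref{force} and Proposition \ref{block}) shows that this effect combines with the geometry of the manifold into an operator in divergence form. The formula remains accurate until two kinks are at a distance of order $\ln(1/T)$, where their attraction dominates. An inequality between energy and dissipation, in the spirit of \cite{OR,SW}, then shows that these two kinks disappear without displacing the others.

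We do not compute $k_0$, and we do not reach the temperatures of order $1/\ln L$ at which new domains should nucleate. We only treat periodic boundary conditions.

\section{Preliminaries}
\subsection{Notation}
Let $A=-\partial_x^2$. We write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(\T_L)$ and $\|\cdot\|$ for the supremum norm. The space $H$ of distributions in $H^{-1}(\T_L)$ with mean zero has the scalar product $(f,g)=\langle f,A^{-1}g\rangle$. Note that $\|f\|_H=L^{3/2}\|f(L\,\cdot)\|_{H^{-1}(\T_1)}$. With $B$ a cylindrical Wiener process in $H$, the equation without reflection is
\begin{equation}\label{abs}
du=-A\big(Au+W'(u)\big)dt+\sqrt{2T}\,dB .
\end{equation}
The constants $c,C$, and those implied by $\lesssim$ and $O$, may depend on $\kappa$ and $U_0$. We write $X\prec Y$, or $X=\Op(Y)$, if $|X|\le L^{k}Y$ for large $L$, with an absolute exponent $k$. The constant $k_0$ is chosen last, so that all these factors $L^k$ are smaller than $T^{-1/1000}$. For each $c>0$ we have $e^{-cL}\le T^{10}$ when $L$ is large. An event is \emph{overwhelming} if its probability is at least $1-e^{-cL^2}$. An intersection of $T^{-3}$ overwhelming events is overwhelming.

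\subsection{Lipschitz approximation}
Let $E_0=(n+2)\sigma+1$, and let $\Phi_t$ be the flow of \eqref{abs} with $T=0$. For a profile $v$ we set
\[
\mu=Av+W'(v),\qquad p(v)=\|\mu'\|_{L^2}.
\]
Along the flow, $\|\partial_tv\|_H=p$ and $d\En/dt=-p^2$.

\begin{Le}\label{sep}
There is $m_1\in(m,1)$ with the following property. Modify $W$ on $\{|u|>(1+m_1)/2\}$ into an even smooth function on $\R$, with $W''>0$ on $[m,\infty)$ and $W''$ constant near infinity. Then, for large $L$, $\En(v)\le E_0$ implies $\|\Phi_tv\|\le m_1$ for all $t\ge1$.
\end{Le}
\Proof Let $m_0=(1+m)/2$. The constants below are the same for all modifications made outside $[-m_0,m_0]$. Since $W''\ge-\kappa$ and $\|f\|_{L^2}^2\le\|f'\|_{L^2}\|f\|_H$, we have $dp^2/dt\le Cp^2$. As $\int p^2dt\le E_0$, we get $p\le C$ for $t\ge1$.

A unit interval in which $|\Phi_tv|$ exceeds $m_0$ carries an energy at least $c$. So every point is at a bounded distance from a unit interval on which $|\Phi_tv|\le m_0$. Testing $\mu$ against a bump function there and using $p\le C$, we obtain $\|\mu\|\le C_1$. At a maximum of $|\Phi_tv|$ this gives $W'(|\Phi_tv|)\le C_1$. Choose $m_1\in(m_0,1)$ with $\psi(m_1)>C_1$. \EProof

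From now on $W$ is modified in this way, and $u$ solves \eqref{abs}. We shall see that $\|u\|\le m_1+o(1)$ with probability tending to one, so that $u$ also solves \eqref{CH}.

Let $z(t)=\sqrt{2T}\int_0^te^{-(t-s)A^2}dB_s$. The usual Gaussian estimates show that $\sup_{t\le1}\|z(t)\|\le L\sqrt T$ on an overwhelming event. Suppose that $v$ solves $\partial_tv=-A(Av+W'(v)-f)$, with $f$ independent of time. Then
\begin{equation}\label{comp}
\sup_{t\le1}\|u(t)-v(t)\|+\|u(1)-z(1)-v(1)\|_{H^1}\prec\|u(0)-v(0)\|+\|f\|+\sup_{t\le1}\|z(t)\| .
\end{equation}
This follows from the mild equation of $u-z-v$, the bound $\|\partial_x^ke^{-tA^2}h\|\lesssim t^{-k/4}\|h\|$ for $k\le3$, and Gronwall's lemma. It also holds when $T=0$.

\subsection{The slow manifold}
The kink $\theta$ solves $\theta'=\sqrt{2W(\theta)}$, $\theta(0)=0$. It is odd. With $a=\sqrt{W''(m)}$ and some $b>0$, we have $\theta(x)=m-be^{-ax}+O(e^{-2ax})$ as $x\to\infty$, and this expansion can be differentiated.

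Let $\xi$ be a configuration of an even number $n$ of points of $\T_L$. Let $U^\xi$ be equal to $s_j$ on $(\xi_j,\xi_{j+1})$, where the signs $s_j$ alternate. We define
\[
q=q^\xi=\tfrac12\theta'*U^\xi,\quad r=Aq+W'(q),\quad V(\xi)=\En(q),\quad \iota=e^{-a\min_j\ell_j},\quad\Lambda=A+W''(q).
\]
Writing $\partial_i=\partial/\partial\xi_i$, we have $\partial_iq=-s_i\theta'(\cdot-\xi_i)$, periodized. Let $\pi_i$ be this function normalized in $L^2$, and let $\Pi$ be the orthogonal projector of $L^2$ with kernel ${\rm span}(\pi_i)$. We always assume $\iota\le2T^{1/20}$.

\begin{Le}\label{man}
\begin{enumerate}
\item[(a)] The residual $r$ and its first two derivatives in $\xi$ are $O(\iota)$ uniformly in $x$.
\item[(b)] With $V_0=-2ab^2\sum_je^{-a\ell_j}$, we have $\nabla V=\nabla V_0+\Op(\iota^{3/2})$ and
$V=n\sigma+V_0+\Op(\iota^{3/2}+e^{-cL})$.
\item[(c)] For all $f\in H^1$, $\ \langle\Lambda f,f\rangle+\sum_i\langle\pi_i,f\rangle^2\ge c\|f\|_{H^1}^2$.
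\end{enumerate}
\end{Le}
\Proof Let $C_i$ be the set of points whose closest kink is $\xi_i$. On $C_i$ we have $q=s_i\theta(\cdot-\xi_i)+R$, where $R$ is the sum of the tails of the other kinks, periodic images included. Each tail $\omega$ satisfies $\omega''=a^2\omega+O(\omega^2)$. Therefore
\[
r=\big(W''(\theta(\cdot-\xi_i))-a^2\big)R+O\Big(\sum_{k\ne i}e^{-2a|x-\xi_k|}\Big)=O(\iota).
\]
The derivatives are treated in the same way, which proves (a).

For (b), $\partial_iV=\langle r,\partial_iq\rangle=-\int_{C_i}rq'+\Op(\iota^{3/2})$, and $-rq'=(q'^2/2-W(q))'$. At the midpoint of the domain $j$, the two neighbouring tails give $q'^2/2-W(q)=-2a^2b^2e^{-a\ell_j}+O(\iota^{3/2})$. This is the formula for $\nabla V$. We integrate it along the segment to an equally spaced configuration, where $V=n\sigma+O(e^{-cL})$. On this segment $\iota$ never exceeds its initial value.

On the line, $A+W''(\theta)$ has the positive ground state $\theta'$ with eigenvalue $0$, and its essential spectrum is $[a^2,\infty)$. So (c) holds for one kink. Localize with a quadratic partition of unity at the scale $\min\ell_j\to\infty$. The errors are $o(1)\|f\|_{L^2}^2$, and (c) follows. \EProof

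The mean of $q^\xi$ is affine in $\xi$. We restrict $\xi$ to the hyperplane on which it equals the mean of $u$. In fixed linear coordinates on this hyperplane, let $e_j$ and $e_{jk}$ be the first and second derivatives of $q$. Set
\[
g_{jk}=(e_j,e_k),\qquad\Tg={\rm span}(e_j)\subset H,
\]
and let $P$ and $P^\perp$ be the orthogonal projectors of $H$ onto $\Tg$ and $\Tg^\perp$. Both $g$ and its inverse $(g^{jk})$ are $\Op(1)$. Repeated coordinate indices are summed. The effective generator will be
\begin{equation}\label{gen}
\LL F=T\,\partial_k(g^{jk}\partial_jF)-g^{jk}\partial_kV\,\partial_jF .
\end{equation}

To compute it we use the signed translations of the domains, $\tau_j=s_j(\partial/\partial\xi_j+\partial/\partial\xi_{j+1})$. They span the hyperplane and their sum is zero. Moreover $\tau_j\ell_i=0$ unless $i=j\pm1$. If $1_j$ is the indicator of the domain $j$, then $\tau_jq=-(\theta'*1_j)'$. Hence $g$ is the quotient, by the constant vectors, of the metric
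\[
G_{jk}=\langle\theta'*1_j,\theta'*1_k\rangle=4m^2\big(\ell_j\delta_{jk}+K_{jk}\big).
\]
The matrix $K$ is constant up to a term which is $O(\iota^{1/2})$ together with its derivatives. A Neumann series for the inverse $(G^{jk})$ gives
\begin{equation}\label{genG}
\LL F=\sum_{j,k}\Big(T\,\tau_j(G^{jk}\tau_kF)-G^{jk}\tau_jV\,\tau_kF\Big),\qquad
G^{jk}=\frac{\delta_{jk}}{4m^2\ell_j}+O\Big(\frac1{\ell_j\ell_k}\Big).
\end{equation}
Suppose that all the lengths are at least $cL$, except possibly the smallest one, $\ell$. Then $G^{ji}=O(1/(\ell L))$ for $j\neq i$, so that
\begin{equation}\label{divG}
\sum_j\tau_jG^{jk}=-4m^2\sum_{i,j}G^{ji}(\tau_j\ell_i)G^{ik}+O(\iota^{1/2})=O\Big(\frac1{\ell L\ell_k}\Big).
\end{equation}

\subsection{The linear equation}
Let $\Lambda_0=\Pi\Lambda\Pi$. Since $\Lambda\partial_iq=\partial_ir$, the operator $\Lambda-\Lambda_0$ has norm $\Op(\iota)$ on $L^2$. The operator $A\Lambda_0$ is self-adjoint and nonnegative on $H$, with kernel $\Tg$. We set $R_t=e^{-tA\Lambda_0}$ and $t_0=T^{-1/400}$.

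\begin{Le}\label{lin}
There is $\gamma>0$ with $1/\gamma\prec1$ such that, for $f\in L^2$ and for bounded $y$ of mean zero,
\[
\|P^\perp R_tAf\|\prec t^{-3/4}e^{-\gamma t}\|f\|_{L^2},\qquad\|P^\perp R_ty\|\prec e^{-\gamma t}\|y\| .
\]
The process $Z(t)=\sqrt{2T}\int_0^tP^\perp R_{t-s}dB_s$ satisfies $\sup_t\E\|Z(t)\|^2\prec T$. On an overwhelming event, $\sup_{t\le t_0}\|Z(t)\|\prec\sqrt T$.
\end{Le}
\Proof Let $h\in\Tg^\perp$, and choose $\lambda$ such that $\Pi h-\lambda\pi_1$ has mean zero. This function differs from $h$ by an element of $\Tg$. Hence $\|h\|_H\le\|\Pi h-\lambda\pi_1\|_H\prec\|\Pi h\|_{L^2}$. By Lemma \ref{man}(c), $A\Lambda_0$ has on $\Tg^\perp$ a spectral gap whose inverse is $\Op(1)$.

Up to factors $\Op(1)$, the form $\langle\Lambda_0h,h\rangle+\|h\|_H^2$ is equivalent to $\|h\|_{H^1}^2$. By duality and interpolation, $(1+A\Lambda_0)^{-3/4}$ maps $H^{-2}$ to $H^1$ with norm $\Op(1)$. The spectral theorem gives the first bound.

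Now let $dy^\flat=-(A^2+1)y^\flat dt+\sqrt{2T}dB$, with $y^\flat(0)=y$. Then
\[
P^\perp R_ty+Z(t)=P^\perp y^\flat(t)+\int_0^tP^\perp R_{t-s}A\big(A-\Lambda_0+A^{-1}\big)y^\flat(s)\,ds,
\]
and $A-\Lambda_0+A^{-1}$ has norm $\Op(1)$ on $L^2$. The other bounds thus follow, after decreasing $\gamma$, from the standard ones for $y^\flat$. \EProof

Let $w_\infty$ have the stationary law of $Z$. The next lemma computes the mean force which the fluctuations exert on the kinks.

\begin{Le}\label{force}
$\E\langle W'''(q)e_j,w_\infty^2\rangle=T\,\partial_j\ln\det g+\Op(T\iota^{1/4})$.
\end{Le}
\Proof We use $i,i'$ for the kinks and $j,k,l$ for the coordinates of the hyperplane. For $f\in L^2$, let $a_i(f)$ be the unique coefficients such that $f-\sum_ia_i(f)\partial_iq\in\Tg^\perp$. They are linear forms of norm $\Op(1)$.

The Cameron-Martin space of $w_\infty$ is $\Tg^\perp\cap H^1$, with squared norm $\langle\Lambda_0h,h\rangle/T$. The projector $\Pi$ maps it bijectively onto ${\rm ran}\,\Pi\cap H^1$ and preserves this norm. So $\varphi=\Pi w_\infty$ has covariance $T\Lambda_0^{-1}$ on ${\rm ran}\,\Pi$, and
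\[
w_\infty=\varphi-\sum_ia_i(\varphi)\partial_iq .
\]
We expand the square and treat the three terms separately.

\Step1 Differentiating $r$ twice gives
\begin{equation}\label{id}
W'''(q)\,\partial_iq\,\partial_{i'}q=-\Lambda\partial_i\partial_{i'}q+O(\iota).
\end{equation}
Since $\Lambda e_j=O(\iota)$, it follows that
\begin{equation}\label{cub}
\langle W'''(q)e_j,\partial_iq\,\partial_{i'}q\rangle\prec\iota .
\end{equation}
Thus the term which is quadratic in the $a_i$ contributes $\Op(T\iota)$.

\Step2 The function $\partial_j\partial_iq$ is a multiple of $\theta''(\cdot-\xi_i)$. It is orthogonal to $\pi_i$, and to the other $\pi_{i'}$ up to $\Op(\iota)$. By \eqref{id}, the cross term contributes
\[
2\sum_i\E\big[a_i(\varphi)\langle\Lambda_0\partial_j\partial_iq,\varphi\rangle\big]+\Op(T\iota)=2T\sum_ia_i(\partial_j\partial_iq)+\Op(T\iota).
\]
The last sum is the trace of the map $v\mapsto a(\partial_j\partial_vq)$ on $\R^n$. Second derivatives of $q$ have mean zero, and $\sum_ia_i(f)\partial_iq=Pf$ when $f$ has mean zero. So this map takes its values in the direction of the hyperplane, and its trace is
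\[
g^{kl}(e_{jk},e_l)=\tfrac12\partial_j\ln\det g .
\]

\Step3 It remains to show that $\E\langle W'''(q)\partial_iq,\varphi^2\rangle\prec T\iota^{1/4}$ for each $i$. Let $d$ be the distance on $\T_L$ and $I=\{x:d(x,\xi_i)\le\min\ell/4\}$. Outside $I$ we have $\partial_iq=O(\iota^{1/4})$. On $I$, the function $W'''(q)\partial_iq$ is odd about $\xi_i$ up to $O(\iota^{1/2})$. It is therefore enough to prove that $\E\varphi(x)^2/T$ is even about $\xi_i$ on $I$, up to $\Op(\iota^{1/2})$.

The covariance of $\varphi/\sqrt T$ is $M^{-1}-(1-\Pi)$, where $M=\Lambda_0+1-\Pi$. On $I$, the kernel of $1-\Pi$ has diagonal $\pi_i^2+\Op(\iota)$, and $\pi_i^2$ is even. We compare $M$ with
\[
M_i=A+W''\big(\theta(d(\cdot,\xi_i))\big)+\pi_i\otimes\pi_i,
\]
which commutes with the reflection about $\xi_i$. Both operators are coercive on $H^1$, as in Lemma \ref{man}(c).

For $x\in I$, let $f=M_i^{-1}\delta_x$. It is bounded and solves $(A+a^2)f=\delta_x+O(e^{-ad(\cdot,\xi_i)})$. Hence $|f|\lesssim e^{-ad(\cdot,x)}+e^{-ad(\cdot,\xi_i)/2}$. Up to an operator of norm $\Op(\iota)$, the difference $M-M_i$ is the sum of $\sum_{i'\neq i}\pi_{i'}\otimes\pi_{i'}$ and of a potential which is $O(\sum_{i'\ne i}e^{-ad(\cdot,\xi_{i'})}+\iota^{1/2})$. So $\|(M-M_i)f\|_{L^2}\prec\iota^{1/2}$. The resolvent identity gives $M^{-1}(x,x)=M_i^{-1}(x,x)+\Op(\iota^{1/2})$, and $M_i^{-1}(x,x)$ is even. \EProof

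\section{The limit process}\label{S2}
\subsection{Absence of multiple collisions}
The generator of \eqref{lim} is $\LL_\infty=\frac12\sum_j\ell_j^{-1}\tau_j^2$, and
\begin{equation}\label{len}
d\ell_j=\ell_{j+1}^{-1/2}dB_{j+1}-\ell_{j-1}^{-1/2}dB_{j-1}.
\end{equation}
For $n=2$ the lengths are constant and the solution is global. Let $n\ge4$, and let $t_c$ be the limit of the times at which $\min\ell_j$ reaches $\delta$, as $\delta\downarrow0$. The $\ell_j$ are bounded martingales, so $\E\int_0^{t_c}dt/\ell_j<\infty$ for all $j$. Thus $t_c$ is finite and the $\xi_i$ converge at $t_c$.

\begin{Prop}\label{simple}
Almost surely, exactly one length vanishes at $t_c$.
\end{Prop}
\Proof By the Markov property and L\'evy's zero-one law, it suffices to bound the probability of this event from below, uniformly in the initial lengths $l_i$. Let $t_i=l_i^2\min(l_{i-1},l_{i+1})$, and choose $j$ which minimizes $t_j$. By symmetry we may assume $l_{j+1}\le l_{j-1}$.

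Let $S$ be the first time at which $\ell_j=0$, or $\ell_i=l_i/2$ for some $i\ne j$, or $\ell_{j+1}=2l_{j+1}$. For small $\varepsilon$ set $v=l_j/(\varepsilon t_j)$. Let $\mathbb Q$ be the law under which $B_{j+1}$ has the drift $-v\sqrt{\ell_{j+1}}$ up to $S$. Then $\ell_j$ has drift $-v$, $\ell_{j+2}$ has drift $v$, and the other lengths are martingales. In particular $\E_{\mathbb Q}S\le\varepsilon t_j$. The relative entropy of $\mathbb Q$ with respect to $\PP$ is therefore at most $v^2l_{j+1}\varepsilon t_j=1/\varepsilon$.

Before $S$, the drift of $\sqrt{\ell_j}$ under $\mathbb Q$ is at most
\[
-\frac v{2\ell_j^{1/2}}-\frac1{16\,l_{j+1}\ell_j^{3/2}}\le-\frac c{\ell_j}\sqrt{\frac v{l_{j+1}}} .
\]
It follows that $\E_{\mathbb Q}\int_0^Sdt/\ell_j\le C\sqrt\varepsilon\,t_j/l_j$. By \eqref{len}, for $i\neq j$ the expected quadratic variation of $\ell_i$ at time $S$ is at most
\[
\frac{C\sqrt\varepsilon\,t_j}{\min(l_{i-1},l_{i+1})}\le C\sqrt\varepsilon\,l_i^2 .
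\]
Doob's inequality shows that, for a small $\varepsilon$ depending only on $n$, we have $\ell_j(S)=0$ with $\mathbb Q$-probability at least $1/2$. On this event the other lengths are positive. By the entropy inequality, its $\PP$-probability is at least $e^{-2-2/\varepsilon}$. \EProof

\subsection{The coarsening rate}
\noindent{\bf\underline{Proof of Theorem \ref{rate}}: } Let $N'=N1_{N\ge4}$ and $\Sigma=1_{N\ge4}\sum_j\sqrt{\ell_j}$, so that $\Sigma\le\sqrt{N'}$. At an annihilation, $\Sigma$ decreases. Between annihilations, its drift is
\[
-\frac18\,1_{N\ge4}\sum_j\ell_j^{-3/2}\big(\ell_{j-1}^{-1}+\ell_{j+1}^{-1}\big)\le-\frac14N'^{7/2},
\]
by the inequality of arithmetic and geometric means and $\sum\ell_j=1$. Since $N'$ is nonincreasing,
\[
t\,(\E N'_{2t})^{7/2}\le4\,\E\Sigma_t\le4\,(\E N'_t)^{1/2}.
\]
So $h(t)=t^{1/3}\E N'_t$ satisfies $h(2t)^{7/2}\le Ch(t)^{1/2}$. As $h$ is bounded on bounded intervals, $h\le C$. This is the upper bound.

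For the lower bound we follow the idea of \cite{KO} and consider $I=\|U-\bar U\|_{H^{-1}}^2$. A primitive of $U-\bar U$ has slope at least $1-|\bar U|$ in absolute value on each domain. Hence $I\ge(1-|\bar U|)^2/(12N^2)$. A direct computation gives
\[
\tau_j^2I=8\ell_j(1-\ell_j)-4(1-s_j\bar U)\ell_j\le8\ell_j .
\]
Thus $\LL_\infty I\le4N$, and $I$ is continuous at annihilations. For $t\le1$, Jensen's inequality and the upper bound give
\[
\frac{(1-|\bar U|)^2}{12(\E N_t)^2}\le\E I_t\le I_0+4\int_0^t\E N_s\,ds\le I_0+Ct^{2/3}.
\]
This is the lower bound when $I_0\le t^{2/3}$. \EProof

\section{Motion of the kinks}
Set $\rho=\sqrt T+\iota$. We say that $u$ is \emph{$\varepsilon$-close to $\xi$} if $u=q^\xi+y$ with $y\in\Tg^\perp$ and $\|y\|\le\varepsilon$.

Suppose only that $y=u-q^\xi$ has mean zero and that $\|y\|\le T^{1/100}$. By the implicit function theorem, there is a displacement $\alpha\prec\|y\|$ in the hyperplane such that $u-q^{\xi+\alpha}$ is orthogonal in $H$ to the tangent space at $\xi+\alpha$. Expanding this condition, we find
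\begin{equation}\label{proj}
g_{jk}\alpha^k=(y,e_j)-\tfrac12(e_{kl},e_j)\alpha^k\alpha^l+(P^\perp y,e_{jk})\alpha^k+\Op(\|y\|^3),
\end{equation}
and $u-q^{\xi+\alpha}=P^\perp y+\Op(\|y\|^2)$.

\begin{Prop}\label{block}
Let $u(0)$ be $\varepsilon$-close to $\xi$, with $\rho\le\varepsilon\le T^{1/25}$. There is an overwhelming event $\G$ on which $\sup_{t\le t_0}\|u(t)-q^\xi\|\prec t_0\varepsilon$, and $u(t_0)$ is $\varepsilon'$-close to a configuration $\xi'$, with
\[
|\xi'-\xi|\prec t_0\varepsilon,\qquad\varepsilon'\prec\rho+t_0^2\varepsilon^2 .
\]
Assume moreover that $\varepsilon\prec\rho$. If the derivatives of $F$ of order $1$, $2$ and $3$ are $O(1)$ within distance $1$ of $\xi$, then
\begin{equation}\label{step}
\E\big[(F(\xi')-F(\xi))1_\G\big]=t_0\Big(\LL F(\xi)+O\big(L^{-10}(T+\iota)\big)\Big).
\end{equation}
\end{Prop}
\Proof We keep $\xi$ fixed during the time $t_0$ and expand $y=u-q^\xi$ to second order.

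\Step1 Let $y_1(t)=R_ty(0)+\sqrt{2T}\int_0^tR_{t-s}dB_s$. We have $y_1=\beta^ke_k+w$, where $\beta$ is a Brownian motion with covariance $2Tt\,g^{-1}$ and $w=R_ty(0)+Z$. The processes $\beta$ and $w$ are independent. Let $\G$ be the event on which $|\beta|\prec\sqrt{Tt_0}$ and $\|Z\|\prec\sqrt T$ on $[0,t_0]$. By Duhamel's formula,
\begin{equation}\label{duh}
y-y_1=-\int_0^tR_{t-s}Af\,ds,\qquad f=r+\big[W'(q+y)-W'(q)-W''(q)y\big]+(\Lambda-\Lambda_0)y .
\end{equation}
Here $\|f\|_{L^2}\prec\iota+\|y\|^2$ as long as $\|y\|\le1$, and $\|PAf\|\prec\|f\|_{L^2}$. Since $t_0^3\varepsilon\le T^{1/40}$, Lemma \ref{lin} and a continuity argument give, on $\G$,
\[
\|y\|\prec t_0\varepsilon,\qquad\|y-y_1\|\prec t_0(\iota+t_0^2\varepsilon^2),\qquad\|P^\perp y(t_0)\|\prec e^{-\gamma t_0}\varepsilon+\rho+t_0^2\varepsilon^2 .
\]
As $e^{-\gamma t_0}\le T$, the first assertion follows from \eqref{proj}, with $\xi'=\xi+\alpha$.

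\Step2 Now let $\varepsilon\prec\rho$, and write $\nu=T+\iota$. We use that $\rho^2\lesssim\nu$ and $t_0^{20}\rho\lesssim1$. On $\G$,
\[
\|y\|\prec t_0\rho,\qquad\|y-y_1\|+|\alpha-\beta(t_0)|\prec t_0^3\nu,\qquad f=r+\tfrac12W'''(q)y_1^2+\Op(t_0^4\rho\nu),
\]
the last error being measured in $L^2$. We insert \eqref{duh} in \eqref{proj}, and use $R_te_j=e_j$ and $\langle r,e_j\rangle=\partial_jV$. With $\beta$ and $w$ taken at time $t_0$, we obtain
\begin{multline}\label{exp}
g_{jk}\alpha^k=g_{jk}\beta^k-t_0\partial_jV-\tfrac12\int_0^{t_0}\langle W'''(q)e_j,y_1^2\rangle\,dt\\
-\tfrac12(e_{kl},e_j)\beta^k\beta^l+(w,e_{jk})\beta^k+\Op(\nu).
\end{multline}

\Step3 We take expectations. The explicit terms in \eqref{exp} are Gaussian polynomials, so removing the indicator of $\G$ from them costs less than $T^2$. The terms which are linear in $\beta$ have mean zero, by independence. By \eqref{cub}, the part of the integral which is quadratic in $\beta$ has mean $\Op(t_0^2T\iota)$.

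We can couple $w$ with a stationary process $w_\infty$ in such a way that $w(t)-w_\infty(t)=R_t(y(0)-w_\infty(0))$. By Lemma \ref{lin}, replacing $w$ by $w_\infty$ changes the mean of the integral by $\Op(\rho^2)$. Lemma \ref{force} and $t_0\iota^{1/4}\lesssim1$ now give
\[
\E[\alpha^j1_\G]=-t_0\,g^{jk}\Big(\partial_kV+\frac T2\partial_k\ln\det g+Tg^{ll'}(e_{ll'},e_k)\Big)+\Op(\nu).
\]
On the other hand, differentiating $g_{kl}=(e_k,e_l)$ gives
\[
\partial_kg^{jk}=-g^{jk}\Big(\tfrac12\partial_k\ln\det g+g^{ll'}(e_{ll'},e_k)\Big).
\]
Therefore
\[
\E[\alpha^j1_\G]=t_0\big(T\partial_kg^{jk}-g^{jk}\partial_kV\big)+\Op(\nu).
\]
Step 2 also gives $\E[\alpha^j\alpha^k1_\G]=2Tt_0g^{jk}+\Op(\nu)$, and $|\alpha|^3\prec\nu$ on $\G$. Taylor's formula yields \eqref{step}, because $t_0\ge L^{k_0/400}$. \EProof

We say that $u$ is \emph{in the tube} at $\xi$ if it is $L^{k_1}\rho$-close to $\xi$, where $k_1$ is a large absolute constant. In one step of duration $t_0$, $\iota$ changes by a factor $1+o(1)$. So, on the events $\G$, the solution stays in the tube at the times $kt_0$ as long as $\iota\le2T^{1/20}$. If $\iota\le e^{-cL}$ and $u$ is only $T^{1/25}$-close to $\xi$, the bound on $\varepsilon'$ shows that it enters the tube within ten steps.

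\section{Annihilation}
\subsection{Energy and dissipation}
Let $\En(v)\le E_0$. A unit interval in which ${\rm dist}(v,\{\pm m\})$ exceeds a fixed $r_0>0$ carries an energy at least $c(r_0)$. So the number of such intervals is bounded, and $\|v\|\le C$. It also follows that $v(L\,\cdot)$ is $o(1)$-close in $L^2$ to a step function with a bounded number of jumps. For such profiles, convergence in $H^{-1}(\T_1)$ implies convergence in $L^2(\T_1)$.

\begin{Le}\label{loj}
Fix $c_*<m$. Let $L$ be large, and let $v\in H^3$ satisfy $\En(v)\le E_0$ and $|\bar v|\le c_*$. Set $\delta=\sqrt L\,p(v)+e^{-cL}$, with $c$ small. Then
\begin{equation}\label{quant}
{\rm dist}\big(\En(v),2\sigma\mathbb Z\big)\lesssim\delta+L\delta^2 .
\end{equation}
If $\delta$ is small, $v$ has a bounded even number $k$ of zeros, it changes sign at each of them, and $|\En(v)-k\sigma|\lesssim\delta+L\delta^2$. If moreover the zeros $\xi$ are at mutual distances of order $L$, then $\|v-q^\xi\|\lesssim\sqrt\delta+e^{-c'L}$ for some $c'>0$.
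\end{Le}
\Proof We may assume that $\delta$ is small, since otherwise \eqref{quant} is trivial.

\Step1 The oscillation of $\mu$ is at most $\delta$. By the condition on the mean, there are two intervals $I_\pm$, of length at least $cL$, on which $|v\mp m|\le r_0$. We take $r_0$ so small that $W''(v)\ge a^2/2$ there. Testing $\mu$ against a cut-off of $I_+$ at the scale $L$ gives $\|\mu\|\lesssim\delta+L^{-1/2}$. At the midpoints $x_\pm$ of $I_\pm$, the maximum principle and the equation give $|v\mp m|+|v'|\lesssim\|\mu\|+\delta$.

Let $D=v'^2/2-W(v)$. We have $(D+\mu v)'=\mu'v$, so $D+\mu v$ has oscillation $O(\delta)$. Comparing its values at $x_+$ and $x_-$, we get $\|\mu\|\lesssim\delta+\|\mu\|^2$. Hence
\[
\|\mu\|+\|D\|\lesssim\delta .
\]

\Step2 Let $r_1=C\sqrt\delta$, with $C$ so large that $W(v)\ge2\|D\|$ whenever ${\rm dist}(v,\{\pm m\})\ge r_1$. At such points $v'\ne0$. Hence $|v|\le m+r_1$, and the circle splits into $k$ intervals on which $v$ passes monotonically between $-m+r_1$ and $m-r_1$, and $k$ intervals on which $|v\mp m|\le r_1$. The number $k$ is even and bounded.

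On an interval of the first kind, the energy density is $\sqrt{2W}\,|v'|+\frac12(|v'|-\sqrt{2W})^2$, and $(|v'|-\sqrt{2W})^2\lesssim\delta^2/W$. Its energy is thus
\[
\sigma+O(r_1^2)+O\Big(\delta^2\int_0^{m-r_1}W^{-3/2}\Big)=\sigma+O(\delta).
\]
On an interval of the second kind, we multiply $Av+W'(v)=\mu$ by $v\mp m$ and integrate. The boundary terms are $O(\delta)$, so the energy is $O(\delta+L\delta^2)$. This proves the estimates on $\En(v)$.

\Step3 On the monotone interval containing the zero $\xi_i$,
\[
|x-\xi_i|=\int_0^{|v|}(2W+2D)^{-1/2}=\theta^{-1}(|v|)+O\big(\delta/W(v)\big).
\]
The error is $O(1)$, and $\theta'=\sqrt{2W(\theta)}$. So $v=\pm\theta(\cdot-\xi_i)+O(\delta/r_1)$ there. On the other intervals, both $v$ and $q^\xi$ are within $O(\sqrt\delta+e^{-c'L})$ of the same well. \EProof

\subsection{Relaxation to the slow manifold}
Let $U$ be a step function with $k$ jumps, $2\le k\le n$. A sequence of states $u$ \emph{satisfies $(\mathrm H_U)$} if $u=v+z$, where $\|z\|\prec\sqrt T$ and
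\[
v(L\,\cdot)\to mU\text{ in }L^2,\qquad\En(v)\le(k+2)\sigma-T^{1/15},\qquad\sup_{t\le1}\|\Phi_tv\|\le m_1 .
\]

\begin{Prop}\label{relax}
Let $u(0)$ satisfy $(\mathrm H_U)$. On an overwhelming event, there is a stopping time $S\lesssim T^{-1/5}$ such that:
\begin{enumerate}
\item[(a)] uniformly on $[0,S]$, $u(t,L\,\cdot)\to mU$ in $L^2$ and $\|u(t)\|\le m_1+o(1)$;
\item[(b)] $u(S)$ is in the tube at a configuration $\xi$ of $k$ points, and $\xi/L$ converges to the jumps of $U$.
\end{enumerate}
\end{Prop}
\Proof The solution has infinite energy, so we follow it by pieces of deterministic trajectories.

\Step1 Let $v_0=v$ and $v_{i+1}=u(i+1)-z_i$, where $z_i$ is the stochastic convolution over $[i,i+1]$. Then $\|u(i)-v_i\|\prec\sqrt T$, with a bound which does not depend on $i$. Define $v(i+t)=\Phi_tv_i$ for $0\le t<1$. By \eqref{comp}, on an overwhelming event and for all times up to $1/T$,
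\[
\|u(t)-v(t)\|\prec\sqrt T,\qquad\|v_{i+1}-\Phi_1v_i\|_{H^1}\prec\sqrt T .
\]
So $\En(v(t))$ decreases at the rate $p^2$, except for jumps of size $\Op(\sqrt T)$ at integer times.

Let $S'$ be the first time at which $p(v(t))\le T^{1/10}$. Before $S'$ the energy loses at least $T^{1/5}/2$ per unit of time, so $S'\lesssim T^{-1/5}$. The jumps of $v$ in $H$, and those of the energy, add up to $\Op(T^{3/10})$. By \eqref{comp} with $T=0$, $\Phi_tv_{i+1}$ is within $\Op(\sqrt T)$ of $\Phi_{1+t}v_i$ for $t\le1$. Lemma \ref{sep} then gives $\|u\|\le m_1+o(1)$ on $[0,S']$.

\Step2 We bound the distance travelled. Let $d(E)={\rm dist}(E,2\sigma\mathbb Z)$. Before $S'$ we have $\delta\le2\sqrt L\,p$ in Lemma \ref{loj}, so that
\[
\frac1p\lesssim\Psi'(\En),\qquad\text{where}\quad\Psi(E)=\int_0^E\min\Big(T^{-1/10},\ \frac{\sqrt L}{d(e)}+\frac L{\sqrt{d(e)}}\Big)\,de .
\]
Between integer times, $\|\partial_tv\|_H=p\lesssim-\frac d{dt}\Psi(\En)$. The jumps of $\Psi(\En)$ add up to $\Op(T^{1/5})$. Consequently
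\[
\sup_{t\le S'}\|v(t)-v_0\|_H\lesssim\Psi(E_0)+1\lesssim\sqrt L\,\ln(1/T)+L=o(L^{3/2}).
\]
After rescaling, the displacement tends to $0$ in $H^{-1}(\T_1)$, hence in $L^2(\T_1)$.

\Step3 At time $S'$, Lemma \ref{loj} applies with $\delta\prec T^{1/10}$. Let $k'$ be the number of zeros of $v(S')$. Then
\[
k'\sigma\le\En(v(S'))+\Op(T^{1/10})\le(k+2)\sigma-T^{1/15}+\Op(T^{1/10}),
\]
and so $k'\le k$. By Step 2, $v(S')$ changes sign within distance $o(L)$ of each rescaled jump of $U$. Hence $k'=k$, and $\|u(S')-q^\xi\|\prec T^{1/20}$, where $\xi$ is the set of zeros.

We move $\xi$ by $\Op(T^{1/20})$ to match the mean of $u$, and then project as in \eqref{proj}. The state is now $T^{1/25}$-close to the new configuration. Ten steps of Proposition \ref{block} bring it into the tube. \EProof

\subsection{Collision of two kinks}
\begin{Prop}\label{coll}
Let $u(0)$ be in the tube at $\xi$, with $n\ge4$ and $\iota\le T^{1/20}$. Assume that $\xi/L$ converges to a configuration in which exactly one length vanishes, and let $U$ be the resulting step function with $n-2$ jumps. Then there is a stopping time $S$ such that, with probability tending to one, $S=o(L^3/T)$, assertion (a) of Proposition \ref{relax} holds, and $u(S)$ satisfies $(\mathrm H_U)$.
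\end{Prop}
\Proof Let $\ell=\ell_1$ be the short length, so that $\ell(0)=o(L)$. We iterate Proposition \ref{block}. We stop when $\iota\ge T^{1/20}$, or when some kink has moved by $cL$, or when an event $\G$ fails. In the last case we leave $\xi$ unchanged. The constant $c$ is so small that the other lengths remain of order $L$ and larger than $\ell$.

\Step1 Only $\tau_0$ and $\tau_2$ act on $\ell$, and the domains $0$ and $2$ are long. By \eqref{genG},
\[
\mathfrak a:=\sum_{j,k}G^{jk}\,\tau_j\ell\,\tau_k\ell\ge\frac cL .
\]
By Lemma \ref{man}(b), $\tau_jV=2a^2b^2\iota\,\tau_j\ell+\Op(\iota^{3/2}+e^{-cL})$. Using also \eqref{divG} for $k=0,2$, we find
\[
\LL\sqrt\ell=-\frac{T\mathfrak a}{4\ell^{3/2}}-\frac{a^2b^2\iota\,\mathfrak a}{\sqrt\ell}+O\Big(\frac T{\ell^{3/2}L^2}\Big)+O\big(L^{-10}(T+\iota)\big).
\]
Therefore
\[
\LL\sqrt\ell\le-cQ,\qquad Q=\frac T{L\ell^{3/2}}+\frac\iota{L\sqrt\ell}.
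\]
The error in \eqref{step} is negligible compared with $Q$. Summing over the steps, we obtain
\begin{equation}\label{budget}
\E\sum t_0Q\lesssim\sqrt{\ell(0)}=o(\sqrt L).
\end{equation}

Since $Q\ge TL^{-5/2}$, the expected duration is $o(L^3/T)$. In particular, the probability that some $\G$ fails tends to $0$.

By \eqref{genG}, \eqref{divG} and \eqref{step}, the increment of any $\xi_i$ in one step has conditional mean
\[
O\Big(t_0\frac T{\ell^2L}+t_0\frac\iota L\Big)=O\big(t_0\sqrt L\,Q\big).
\]
Its conditional second moment is $O(t_0T/\ell+t_0L^{-10}\iota)=O(t_0L^{3/2}Q)$. By \eqref{budget} and Doob's inequality, the maximal displacement of the kinks is $o(L)$ in probability. So, with probability tending to one, we stop because $T^{1/20}\le\iota\le2T^{1/20}$.

\Step2 At that time, $\|u-q\|\prec\iota$. We wait one more unit of time, and apply \eqref{comp} to the stationary solution $q$, with $f=r$. The new state is $v+z$, where $\|z\|\prec\sqrt T$ and $\|v-q\|_{H^1}\prec\iota$. By Lemma \ref{man},
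\[
\En(v)\le V+\langle r,v-q\rangle+C\|v-q\|_{H^1}^2\le n\sigma-c\iota\le n\sigma-T^{1/15}.
\]
Finally, \eqref{comp} with $T=0$ shows that $\Phi_tv$ stays within $\Op(\iota)$ of $q$ for $t\le1$, and $\|q\|\le m$. This is $(\mathrm H_U)$. \EProof

\section{Convergence of the solutions}
\noindent{\bf\underline{Proof of Theorem \ref{main}}: } The proof has three steps.

\Step1 We check that the initial data satisfy $(\mathrm H_{U_0})$, with $z=0$. Suppose that $v(L\,\cdot)\to mU_0$ in $L^2$. Then $v$ makes $n$ passages between the wells, up to $o(1)$, so that
\[
\En(v)\ge\int\sqrt{2W(v)}\,|v'|\ge n\sigma-o(1)+\int_m^{\max(m,\|v\|)}\sqrt{2W}.
\]
If also $\En(v)\le n\sigma+o(1)$, we get $\|v\|\le m+o(1)$. This applies to $u_L(0)$, whose energy is therefore unchanged by the modification of $W$. It also applies to $\Phi_tu_L(0)$ for $t\le1$, which is within distance $\sqrt{E_0}$ of $u_L(0)$ in $H$.

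The time $S$ of Proposition \ref{relax} is negligible on the scale $L^3/T$. So it suffices to prove the convergence, together with the bound $\|u\|\le m_1+o(1)$, for every deterministic sequence of states in the tube such that $\xi/L$ converges to $n$ distinct points. We do so by induction on $n$.

\Step2 We iterate Proposition \ref{block}. One step lasts $h=t_0T/(2m^2L^3)$ in the rescaled time, and $h\to0$. On a bounded interval of the rescaled time, all the events $\G$ occur with probability tending to one.

Fix $\delta>0$. As long as $\min\ell_j\ge\delta L$, we have $\iota\le e^{-a\delta L}\le T^{10}$. Apply \eqref{step} to $F(\xi)=f(\xi/L)$, with $f$ smooth. By \eqref{genG} and \eqref{divG},
\[
\E\big[(F(\xi')-F(\xi))1_\G\big]=h\Big(\LL_\infty f(\xi/L)+O(1/L)\Big).
\]
The jumps of $\xi/L$ tend to $0$ uniformly. By the diffusion approximation theorem \cite[Theorem 7.4.1]{EK}, localized to $\{\min\ell_j>\delta\}$, the process $\xi/L$ converges in law to the solution of \eqref{lim} up to the exit from this set, for all but countably many $\delta$. During this time $\|u-q^\xi\|\to0$. Hence $u(L\,\cdot)-mU^{\xi}(L\,\cdot)\to0$ uniformly in $L^2(\T_1)$, and $\|u\|\le m+o(1)$. For $n=2$ the limiting lengths are constant, and the proof is complete.

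\Step3 Let $n\ge4$. By a diagonal argument, we can let $\delta=\delta_L$ tend to $0$ so slowly that $\iota\le T^{1/20}$ at the exit time, and that the stopped process and its exit time converge jointly in law to $(\xi(\cdot\wedge t_c),t_c)$. By Proposition \ref{simple}, exactly one length vanishes in the limit.

We use the strong Markov property at the exit time and Skorohod's representation theorem, and we apply Proposition \ref{coll} and then Proposition \ref{relax}. In a time which is negligible on the scale $L^3/T$, the solution returns to the tube with $n-2$ kinks. Their rescaled positions converge to the jumps of $U_{t_c}$. Meanwhile the rescaled profile moves by $o(1)$ in $L^2$, and $\|u\|\le m_1+o(1)$. The induction hypothesis applies from that time on, and the concatenated paths converge in $\mathcal C([0,\infty);L^2(\T_1))$.

Finally, $m_1+o(1)<(1+m_1)/2$. With probability tending to one, the modification of $W$ is thus never felt on a bounded interval of the rescaled time. On this event $u$ coincides with $u_L$, which does not touch $\pm1$. \EProof

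\end{document}
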